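\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathcal I}
\newcommand{\Q}{\mathcal Q}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Schr\"odinger maximal estimates on the circle below the exponent $1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On $\T^d$ with $d\ge2$, the threshold for almost everywhere convergence of the Schr\"odinger evolution was recently shown to be $d/(d+2)$. We prove that this formula is false in the remaining dimension. On the circle, convergence holds for every datum in $H^s$ with $s>3/10$, whereas the best known condition was $s>1/3$. The result comes from an $L^5$ maximal estimate whose regularity is sharp up to the endpoint. We also prove the conjectured $L^4$ level set bound at all heights $\lambda\ge N^{5/16}$, and we show that the largest Hausdorff dimension of a divergence set is exactly $2-4s$ for $5/16\le s<1/2$.
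\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivations}
Let $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. For $f\in L^2(\T)$, put
\[
 S_k(t)f(x)=\sum_{|n|\le k}\widehat f(n)e(nx+n^2t),\qquad
 e^{it\Delta}f(x)=\lim_{k\to\infty}S_k(t)f(x).
\]
Up to a linear change of variables, this is the solution of $i\partial_tu+\Delta u=0$ with datum $f$. Carleson's problem is to find those $s$ for which $e^{it\Delta}f\to f$ almost everywhere as $t\to0$, for all $f\in H^s$.

On the real line the answer is $s\ge1/4$, by Carleson \cite{Car} and Dahlberg--Kenig \cite{DK}. On $\T^d$, Strichartz estimates give convergence for $s>d/(d+2)$; see Moyua--Vega \cite{MV} for $d=1$ and Compaan--Luc\`a--Staffilani \cite{CLS} in general. Cen--Gao--Zhang \cite[Theorem~1.1]{CGZ} and, independently, Fenves--Tan \cite{FT} proved that convergence fails for $s<d/(d+2)$ when $d\ge2$. Their constructions do not work on the circle, and both papers leave this case open.

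On the circle, the threshold has been known to lie in $[1/4,1/3]$ since \cite{MV}. The value $1/3$ comes from Bourgain's $L^6$ estimate \cite{Bou}. The sharp form of that estimate in \cite{DFGGL} does not change the power. In fact, $1/3$ is optimal for general convex sequences in place of the squares, by an example of Fu, Ren and Wang recalled in \cite[Section~1]{Dem}. Any improvement must therefore use arithmetic.

Demeter \cite{Dem} conjectured that, if $\sum|a_n|^2=1$, then
\begin{equation}\label{eq:conj}
 \Big|\Big\{x\in\T:\ \sup_t\Big|\sum_{|n|\le N}a_ne(nx+n^2t)\Big|\ge\lambda\Big\}\Big|
 \lesssim_\epsilon N^{1+\epsilon}\lambda^{-4}
\end{equation}
for all $\lambda\ge N^{1/4}$. This would give the threshold $1/4$. For constant coefficients it was proved by Barron \cite{Bar}. For arbitrary coefficients, Demeter proved it for $\lambda\ge N^{7/20}$. Since $7/20>1/3$, this range has no consequence for almost everywhere convergence. Fenves--Tan \cite[Section~4]{FT} single out the question of whether the height $N^{1/3}$ can be reached on a set of measure comparable to one. We show that it cannot.

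\subsection{Main results}

\begin{theorem}[Convergence below $1/3$]\label{thm:main}
Let $s>3/10$ and $f\in H^s(\T)$. For almost every $x$, the sums $S_k(t)f(x)$ converge uniformly in $t\in\R$, and
\[
 \lim_{t\to0}e^{it\Delta}f(x)=f(x).
\]
Moreover,
\begin{equation}\label{eq:L5}
 \Big\|\sup_{t\in\R}|e^{it\Delta}f|\Big\|_{L^5(\T)}\lesssim_s\|f\|_{H^s(\T)}.
\end{equation}
The estimate \eqref{eq:L5} is false for every $s<3/10$.
\end{theorem}

Together with \cite{CGZ,FT}, this shows that the threshold on $\T^d$ equals $d/(d+2)$ if and only if $d\ge2$. The theorem follows from a bound for large values.

\begin{theorem}[Level sets]\label{thm:level}
Let $N\ge1$, $\lambda>0$ and $\sum_{|n|\le N}|a_n|^2\le1$. Suppose that $x_1,\dots,x_R\in\T$ are $1/N$-separated and that, for some times $t_r$,
\[
 \Big|\sum_{|n|\le N}a_ne(nx_r+n^2t_r)\Big|\ge\lambda\qquad(1\le r\le R).
\]
Then, for every $\epsilon>0$,
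\begin{equation}\label{eq:level}
 R\lesssim_\epsilon N^\epsilon\big(N^2\lambda^{-4}+N^7\lambda^{-20}\big).
\end{equation}
In particular, \eqref{eq:conj} holds for all $\lambda\ge N^{5/16}$.
\end{theorem}

\begin{remark}
We do not reach the conjectured exponent $1/4$. Almost everywhere convergence for $1/4\le s\le3/10$ is left open, as is \eqref{eq:conj} for $N^{1/4}<\lambda<N^{5/16}$. We make no claim about $s=d/(d+2)$ when $d\ge2$.
\end{remark}

\begin{remark}
The proof starts as in \cite{Bou,Dem}, by joining two large values when their difference lies on a major arc. Studying this graph through common neighbours and common divisors of denominators is Demeter's idea, and Lemma~\ref{lem:point} is close to his counting lemmas. Lemma~\ref{lem:time} is a form of Bourgain's combination of orthogonality with the divisor bound.

There are two further steps. First, we remove the common divisor at each vertex by an exact rescaling. The weighted choice of that divisor is in the spirit of Koukoulopoulos--Maynard \cite{KM}. Second, we show that a counterexample has many points at nearly the same time, and we apply orthogonality to these points with two denominators at once (Lemma~\ref{lem:bohr}). This step was suggested by the reduction modulo one element in the Lev--Smeliansky proof of Freiman's $3k-4$ theorem \cite{LS}. No result of \cite{Dem,KM,LS} is used in the proof.
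\end{remark}

\subsection{Organization}
Section~\ref{sec:main} deduces both theorems from a proposition about major arc graphs. Section~\ref{sec:graph} proves that proposition; each lemma there is proved after it has been used. Section~\ref{sec:supp} treats larger Lebesgue exponents and divergence sets.

\subsection{Notation}
We use the following notation and standard facts.
\begin{itemize}
\item $\|x\|$ is the distance from $x$ to $\Z$. Points are $\eta$-separated if their mutual distances are at least $\eta$. We write $A\lessapprox B$ if $A\le C_\epsilon N^\epsilon B$ for every $\epsilon>0$.
\item The number of divisors of $n$ satisfies $d(n)\lessapprox1$ for $0<|n|\le N^{10}$.
\item The large sieve \cite{Mon} states that, for $\eta$-separated $x_j\in\T$ and $H\ge1$,
\begin{equation}\label{eq:sieve}
 \sum_{|h|\le H}\Big|\sum_jc_je(hx_j)\Big|^2\lesssim(H+\eta^{-1})\sum_j|c_j|^2.
\end{equation}
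\item For $V\ge1$, we fix a trigonometric polynomial $\Phi_V\ge0$ of degree at most $V$, with coefficients $O(1/V)$, such that $\Phi_V(\theta)\ge1$ when $\|\theta\|\le2/V$. One can take $C/V$ times a sum of boundedly many translates of a Fej\'er kernel. Note that $\Phi_V\lesssim1$.
\end{itemize}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:level}}\label{sec:main}

Given powers of two $1\le Q\le N$, put
\[
 L=N/Q,\qquad U=LN.
\]
We say that $z=(x,t)$ and $z'=(x',t')$ in $\T^2$ are \emph{linked by} a positive integer $q$ if there is an integer $a$ with
\begin{equation}\label{eq:link}
 \|q(x-x')\|\le\frac1L,\qquad |q(t-t')-a|\le\frac1U,\qquad \gcd(a,q)=1.
\end{equation}
This relation is symmetric and does not depend on the real representatives of $t$ and $t'$. The following proposition is proved in Section~\ref{sec:graph}.

\begin{proposition}[Major arc graphs]\label{prop:graph}
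Let $1\le D_0\le Q\le N$ be powers of two and let $K\ge1$. Let $Z\subset\T^2$ consist of $R$ points with $1/N$-separated first coordinates. Suppose that at least $R^2/K$ ordered pairs of points of $Z$ are linked by some $q\in[D_0,2D_0)$. Then
\[
 R\lessapprox QK^2+Q^5K^4N^{-3}.
\]
\end{proposition}

We also need a classical kernel bound, whose proof we include at the end of the section. Fix a smooth $\psi\ge0$, supported in $[-2,2]$ and equal to one on $[-1,1]$, and put
\[
 \mathcal K(x,t)=\sum_n\psi(n/N)e(nx+n^2t).
\]

\begin{lemma}\label{lem:kernel}
For each $(x,t)\in\R^2$ there are coprime integers $a$ and $q\ge1$ such that
\[
 H:=\max\{q,\ N\|qx\|,\ N^2|qt-a|\}\le N
 \qquad\text{and}\qquad|\mathcal K(x,t)|\lesssim NH^{-1/2}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
We may assume that $N\ge2$ is a power of two and that $R\ge1$. Write $z_r=(x_r,t_r)$. For suitable unimodular numbers $c_r$, the Cauchy--Schwarz inequality gives
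\[
 \lambda^2R^2\le\sum_n\psi(n/N)\Big|\sum_rc_re(nx_r+n^2t_r)\Big|^2
 \le\sum_{r,r'}|\mathcal K(z_r-z_{r'})|.
\]
Apply Lemma~\ref{lem:kernel} to each difference, and sort the pairs according to powers of two with $Q/2<H\le Q$ and $D_0\le q<2D_0$. There are $O(\log^2N)$ classes. Take the class with the largest contribution and write its cardinality as $R^2/K$, so that $K\ge1$. Then $\lambda^2\lessapprox NQ^{-1/2}K^{-1}$, that is,
\[
 QK^2\lessapprox N^2\lambda^{-4}.
\]
Each pair in the class satisfies \eqref{eq:link}. Since $Q^5K^4\le(QK^2)^5$, Proposition~\ref{prop:graph} gives \eqref{eq:level}.

Finally, apply \eqref{eq:level} to a maximal $1/N$-separated subset of the level set in \eqref{eq:conj}. The level set has measure at most $2R/N$. The first term in \eqref{eq:level} dominates when $\lambda\ge N^{5/16}$, and \eqref{eq:conj} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
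Put $\mathcal Mf(x)=\sup_{k,t}|S_k(t)f(x)|$. Suppose first that $\|f\|_2=1$ and that $\widehat f$ is supported in $[-N,N]$, with $N\ge2$. We claim that
\begin{equation}\label{eq:cover}
 \{\mathcal Mf\ge\lambda\}\text{ is covered by }\lessapprox N^2\lambda^{-4}+N^7\lambda^{-20}\text{ arcs of length }2/N.
\end{equation}

We use the Rademacher--Menshov argument. For $k\le N$, the integers in $[-k,k]$ split into $O(\log N)$ dyadic intervals $I$. Let $f_I$ be the part of $f$ with frequencies in $I$. If $\mathcal Mf(x)\ge\lambda$, then $|e^{it\Delta}f_I(x)|\gtrsim\lambda/\log N$ for some $I$ and $t$. By Theorem~\ref{thm:level}, the number of $1/N$-separated points at which this happens for a given $I$ is
\[
 \lessapprox N^2\lambda^{-4}\|f_I\|_2^4+N^7\lambda^{-20}\|f_I\|_2^{20}.
\]
Since $\|f_I\|_2\le1$ and $\sum_I\|f_I\|_2^2\lesssim\log N$, summing over $I$ proves \eqref{eq:cover}.

We have $\mathcal Mf\le2N^{1/2}$ everywhere. Therefore
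\begin{equation}\label{eq:L5N}
 \int_\T(\mathcal Mf)^5\lessapprox N^{3/2}+\int_{N^{3/10}}^{2N^{1/2}}\big(N+N^6\lambda^{-16}\big)\,d\lambda\lesssim N^{3/2}.
\end{equation}

Now let $f\in H^s$ with $s>3/10$. Write $f=\sum_{j\ge1}f_j$, where $f_1$ has frequencies $|n|\le2$, and $f_j$ has frequencies $2^{j-1}<|n|\le2^j$ for $j\ge2$. By \eqref{eq:L5N},
\[
 \sum_j\|\mathcal Mf_j\|_5\lesssim_\epsilon\sum_j2^{j(3/10+\epsilon)}\|f_j\|_2\lesssim_s\|f\|_{H^s}
\]
for small $\epsilon$. Hence $\sum_j\mathcal Mf_j(x)<\infty$ almost everywhere. For $k,k'\ge2^J$ we have
\begin{equation}\label{eq:cauchy}
 \sup_t|S_k(t)f(x)-S_{k'}(t)f(x)|\le2\sum_{j>J}\mathcal Mf_j(x).
\end{equation}
Thus, for almost every $x$, the partial sums converge uniformly to a continuous function of $t$. Its value at $t=0$ is $f(x)$ almost everywhere, because $S_k(0)f\to f$ in $L^2$. Its modulus is at most $\sum_j\mathcal Mf_j(x)$, which gives \eqref{eq:L5}.

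For the last assertion, take $f=\sum_{|n|\le N}e(nx)$ and $t=0$. Then $\|f\|_5\gtrsim N^{4/5}$, while $\|f\|_{H^s}\lesssim_sN^{1/2+s}$ for $s\ge0$. So \eqref{eq:L5} forces $s\ge3/10$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Dirichlet's theorem gives coprime $a$ and $q\le N$ with $|qt-a|\le1/N$. Then $H\le N$. Put $\beta=t-a/q$, $\ell=\max\{1,N^2|\beta|\}$ and $H_0=q\ell\le H$.

The Fourier coefficients of $n\mapsto e(an^2/q)$ on $\Z/q\Z$ are normalized Gauss sums, of modulus at most $(2/q)^{1/2}$. Poisson summation therefore gives
\[
 |\mathcal K(x,t)|\lesssim q^{-1/2}\sum_{b\in\Z}|J(x-b/q)|,\qquad
 J(y)=\int\psi(\xi/N)e(y\xi+\beta\xi^2)\,d\xi.
\]
We have $|J(y)|\lesssim N\ell^{-1/2}(1+N|y|/\ell)^{-2}$. This follows from van der Corput's lemma if $N|y|\le10\ell$, and from three integrations by parts otherwise. Since $H_0\le N$,
\[
 |\mathcal K(x,t)|\lesssim\frac N{H_0^{1/2}}\sum_b\Big(1+\frac{N|qx-b|}{H_0}\Big)^{-2}
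 \lesssim\frac N{H_0^{1/2}}\Big(\frac{H_0}H\Big)^2\le\frac N{H^{1/2}}.\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{prop:graph}}\label{sec:graph}

Fix $0<\delta<1/100$ and put $G=N^\delta$. It suffices to prove the proposition with an additional factor $G^{15}$, with constants depending on $\delta$, and for $N$ large in terms of $\delta$. Separation gives $R\le N=QL$. If $L<G^{12}$, then $R\le G^{12}Q$ and there is nothing to prove. So we assume throughout this section that
\[
 L\ge G^{12}.
\]
We write
\[
 \Xi=1+\frac Q{L^2},\qquad \Lambda(K)=K+\frac{K^3\Xi}L.
\]

Partition $\T^2$ into half-open rectangles $\Theta$ with side lengths $1/L$ in $x$ and $1/U$ in $t$. Let $\I$ be a finite set of pairs $(z,q)$, where $z\in\T^2$ and $q$ is a positive integer. We call these pairs \emph{incidences}. The \emph{cells} and the \emph{energy} of $\I$ are
\[
 \mathcal C(q,\Theta)=\{z:(z,q)\in\I,\ qz\in\Theta\},\qquad
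 E(\I)=\sum_{q,\Theta}\big(\#\mathcal C(q,\Theta)\big)^2.
\]
We call $q$ the denominator of $\mathcal C(q,\Theta)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:union}
 E(\I_1\cup\dots\cup\I_k)\le k\sum_{i=1}^kE(\I_i).
\end{equation}

\subsection{Removing common divisors}
The proposition follows by applying the next lemma at both ends of the edges.

\begin{lemma}[One-sided energy bound]\label{lem:one}
Let $Z$ and $D_0$ be as in Proposition~\ref{prop:graph}, and let $1\le K\le G^{-4}L$. Let $\mathcal G$ be a set of at least $R^2/K$ triples $(z,z',q)$ such that $z,z'\in Z$ are linked by $q\in[D_0,2D_0)$. Then there is $\mathcal G'\subset\mathcal G$ with $\#\mathcal G'\ge G^{-2}\#\mathcal G$ such that
\[
 \I=\{(z,q):(z,z',q)\in\mathcal G'\text{ for some }z'\}
\]
satisfies $E(\I)\lessapprox G^8\Lambda(K)QR$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
If $K^2>L$, then $R\le QL\le QK^2$. So assume $K^2\le L$, which implies $K\le G^{-6}L$.

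Apply Lemma~\ref{lem:one} to the set of all linked triples, obtaining $\mathcal G'$ and $\I_1$. Apply it again to $\mathcal G'$, with $z$ and $z'$ interchanged and with $G^2K$ in place of $K$. We obtain $\mathcal G''\subset\mathcal G'$ and $\I_2$ with
\[
 \#\mathcal G''\ge G^{-4}R^2/K,\qquad
 E(\I_1)\lessapprox G^8\Lambda(K)QR,\qquad
 E(\I_2)\lessapprox G^{14}\Lambda(K)QR.
\]
If $(z,z',q)\in\mathcal G''$, then $(z,q)\in\I_1$ and $(z',q)\in\I_2$. By \eqref{eq:link}, the points $qz$ and $qz'$ lie in equal or neighbouring rectangles. Hence $\#\mathcal G''\le9E(\I_1)^{1/2}E(\I_2)^{1/2}$, and
\[
 R\lessapprox G^{15}QK\Lambda(K)
 =G^{15}\Big(QK^2+\frac{QK^4}L+\frac{Q^2K^4}{L^3}\Big).
\]
The second term in parentheses is at most the first, and the third equals $Q^5K^4N^{-3}$.
\end{proof}

We reduce Lemma~\ref{lem:one} to the case where the denominators at each point are nearly coprime.

\begin{lemma}[Nearly coprime denominators]\label{lem:coprime}
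Let $1/2<D\le Q$, $1\le K\le L/G$ and $P\ge1$. Let $X\subset\T^2$ have $1/(DL)$-separated first coordinates. Let $Z'$ be a family of $R\ge1$ points of $\T^2$, with repetitions allowed. Suppose that each $z\in X$ has a set $\Q_z$ of integers in $[D,2D)$, with $P\le\#\Q_z<2P$, such that:
\begin{enumerate}
\item[(a)] for each $q\in\Q_z$, the point $z$ is linked by $q$ to at least $R/(KP)$ members of $Z'$;
\item[(b)] for each $q_0\in\Q_z$, at least $P/2$ elements $q\in\Q_z$ satisfy $\gcd(q,q_0)\le G$.
\end{enumerate}
Then $\I=\{(z,q):z\in X,\ q\in\Q_z\}$ satisfies $E(\I)\lessapprox G^2\Lambda(K)D\,\#X$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Let $\deg z$ be the number of triples in $\mathcal G$ with first entry $z$. Discard those with $\deg z<R/(2K)$. At least half of $\mathcal G$ remains.

Fix a remaining $z$. By dyadic pigeonholing there are $s_z\ge1$ and a set $\Q_z^0$ such that each $q\in\Q_z^0$ occurs in at least $s_z$ triples with first entry $z$, and
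\[
 s_z\#\Q_z^0\gtrsim\deg z/\log N.
\]
Choose a positive integer $g_z$ maximizing $g^\delta\,\#(\Q_z^0\cap g\Z)$, and put $\Q_z=\Q_z^0\cap g_z\Z$. Then $g_z<2D_0\le2N$. Comparison with $g=1$ gives $\#\Q_z\ge(2N)^{-\delta}\#\Q_z^0$. So, for large $N$,
\begin{equation}\label{eq:deg}
 s_z\#\Q_z\ge4G^{-2}\deg z\ge2G^{-2}R/K.
\end{equation}
Let $\mathcal G'$ consist of the remaining triples with $q\in\Q_z$. By \eqref{eq:deg}, $\#\mathcal G'\ge G^{-2}\#\mathcal G$.

For an integer $k>G$, comparison with $g=kg_z$ gives
\[
 \#(\Q_z\cap kg_z\Z)\le N^{-\delta^2}\#\Q_z.
\]
Given $q_0\in\Q_z$, sum this over the divisors $k>G$ of $q_0/g_z$. The divisor bound shows that, for large $N$,
\begin{equation}\label{eq:broad}
 \#\{q\in\Q_z:\gcd(q/g_z,q_0/g_z)\le G\}\ge\tfrac12\#\Q_z.
\end{equation}

Let $Z_g$ be the set of remaining $z$ with $g_z=g$, and let $\I_g$ be the corresponding part of $\I$. A denominator $q$ occurs in $\I_g$ only if $g\mid q$. The Cauchy--Schwarz inequality in each cell and the divisor bound give
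\begin{equation}\label{eq:sumg}
 E(\I)\lessapprox\sum_gE(\I_g).
\end{equation}

Fix $g$ with $Z_g\ne\emptyset$ and put $D=D_0/g$, so that $1/2<D\le Q$. For fixed $x$, the condition $\|gx-gx^*\|<1/(DL)$ confines $x^*$ to $g$ arcs of length $2/(D_0L)$. Each arc contains at most $1+2Q/D_0\le3Q/D_0$ first coordinates of $Z$. Greedy colouring therefore splits $Z_g$ into at most $3Q/D$ sets, on each of which the numbers $gx$ are $1/(DL)$-separated. Split each set further according to the power of two $P$ with $P\le\#\Q_z<2P$.

For each resulting set $Z^*$, apply Lemma~\ref{lem:coprime} with
\[
 X=gZ^*,\qquad Z'=(gz')_{z'\in Z},
\]
with the sets $g^{-1}\Q_z$, and with $G^2K$ in place of $K$. If $z,z'$ are linked by a multiple $q$ of $g$, then $gz,gz'$ are linked by $q/g$. So (a) follows from \eqref{eq:deg}, and (b) is \eqref{eq:broad}. The energy is unchanged by this rescaling, since $(q/g)(gz)=qz$. By \eqref{eq:union},
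\[
 E(\I_g)\lessapprox\frac QD\cdot G^2\Lambda(G^2K)D\,\#Z_g\le G^8\Lambda(K)Q\,\#Z_g.
\]
Inserting this in \eqref{eq:sumg} completes the proof.
\end{proof}

\subsection{The nearly coprime case}
For the rest of the section, $1/2<D\le Q$ and all denominators lie in $[D,2D)$. Note that $U=QL^2\ge100D$. Divide the time circle into $\lceil2DU\rceil$ equal half-open arcs, called \emph{slots}. Their common length lies between $1/(3DU)$ and $1/(2DU)$. A \emph{fibre} is the set of points of one cell whose times lie in one slot.

We need three lemmas. The first disposes of small fibres.

\begin{lemma}[Orthogonality in time]\label{lem:time}
Let $X\subset\T^2$ have $1/(DL)$-separated first coordinates. Let $\I$ be a set of incidences $(z,q)$ with $z\in X$, all of whose fibres have fewer than $2m$ points. Then $E(\I)\lessapprox mD\,\#X$.
\end{lemma}

The second says that a single point can be linked to few fibres of a cell.

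\begin{lemma}[A point and a cell]\label{lem:point}
Let $\mathcal C$ be a cell with denominator $q_0$, and let $z'\in\T^2$. Consider the pairs $(F,q)$ such that $F$ is a fibre of $\mathcal C$, $\gcd(q,q_0)\le G$, and some point of $F$ is linked to $z'$ by $q$. Each $F$ occurs in at most one pair, and there are at most $C_1G^2\Xi$ pairs, where $C_1$ is an absolute constant.
\end{lemma}

The third will be applied to the spatial differences within one fibre.

\begin{lemma}[Two denominators]\label{lem:bohr}
Let $Y\subset\T$ be $1/(DL)$-separated, and suppose that $\|q_0y\|\le1/L$ for all $y\in Y$, where $q_0\in[D,2D)$ is an integer. Let $\nu\ge6G$ satisfy $\#Y\le16\nu L/G$. Let $W$ be a set of integers $q\in[D,2D)$ with
\[
 \gcd(q,q_0)\le G\qquad\text{and}\qquad\#\{y\in Y:\|qy\|\le2/L\}\ge\nu.
\]
Then
\[
 \nu^3\,\#W\lessapprox(\#Y)^2D/L.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:coprime}]
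We may assume that $X$ is nonempty. Note that $\#X\le DL\le N$. Sort the fibres of $\I$ by dyadic size and keep one size. Then sort the cells of what remains by dyadic size and keep one size. By \eqref{eq:union}, this can be done so that the resulting set $\I'\subset\I$ satisfies $E(\I)\lessapprox E(\I')$. All nonempty fibres of $\I'$ have size in $[m,2m)$, and all nonempty cells have size in $[\kappa,2\kappa)$, for some $m$ and $\kappa$.

If $m\le48GK$, Lemma~\ref{lem:time} gives the conclusion. Assume that $m>48GK$. Since
\[
 E(\I')\le2\kappa\,\#\I'\le4\kappa P\,\#X,
\]
it is enough to prove that
\begin{equation}\label{eq:goal}
 \kappa P\lessapprox G^2K^3\Xi D/L.
\end{equation}

Fix a nonempty cell $\mathcal C$ of $\I'$, with denominator $q_0$. It has at most $2\kappa/m$ nonempty fibres. By Lemma~\ref{lem:point}, each $z'$ gives rise to at most
\[
 B=\min\{2\kappa/m,\ C_1G^2\Xi\}
\]
pairs $(F,q)$. Put $\nu=\kappa/(4KB)$. Then
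\begin{equation}\label{eq:nu}
 \nu\ge\frac m{8K}\qquad\text{and}\qquad\nu\ge\frac\kappa{4C_1G^2K\Xi}.
\end{equation}

For $z=(x,t)\in\mathcal C$, let $Y_z$ be the set of differences $x^*-x$, where $(x^*,t^*)$ ranges over the fibre of $\mathcal C$ containing $z$. Call $(z,q)$ \emph{thin} if $z\in\mathcal C$, $q\in\Q_z$, $\gcd(q,q_0)\le G$, and fewer than $\nu$ elements $y\in Y_z$ satisfy $\|qy\|\le2/L$. Here $\Q_z$ is the original set in the statement.

We count the triples $(z,q,z')$ with $(z,q)$ thin, $z'\in Z'$, and $z$ linked to $z'$ by $q$. Fix $z'$ and one of its pairs $(F,q)$. Any two points of $F$ linked to $z'$ by $q$ satisfy $\|q(x^*-x)\|\le2/L$. If one of them forms a thin pair with $q$, there are therefore fewer than $\nu$ of them. Hence there are at most $RB\nu$ triples.

By (a), each thin pair occurs in at least $R/(KP)$ triples. So the number of thin pairs is at most
\[
 KPB\nu=\kappa P/4.
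\]
Since $\#\mathcal C\ge\kappa$, some $z\in\mathcal C$ belongs to at most $P/4$ thin pairs. For this $z$ we have $q_0\in\Q_z$. By (b), there is a set $W\subset\Q_z$ with $\#W\ge P/4$ such that, for each $q\in W$, we have $\gcd(q,q_0)\le G$ and $(z,q)$ is not thin.

We apply Lemma~\ref{lem:bohr} to $Y_z$ and $W$. The set $Y_z$ is $1/(DL)$-separated, and $\|q_0y\|\le1/L$ on $Y_z$ by the definition of a cell. By \eqref{eq:nu},
\[
 \nu\ge6G\qquad\text{and}\qquad\#Y_z<2m\le16K\nu\le16\nu L/G.
\]
The lemma gives $\nu^3P\lessapprox(K\nu)^2D/L$, that is, $\nu P\lessapprox K^2D/L$. The second inequality in \eqref{eq:nu} now yields \eqref{eq:goal}.
\end{proof}

\subsection{The three counting lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:time}]
For a slot $\sigma$, let $t_\sigma$ be its left endpoint, and let $w_\sigma\ge0$ be the square root of the number of points of $X$ with time in $\sigma$. Let $n(q,\Theta,\sigma)$ be the size of the corresponding fibre. Then
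\[
 E(\I)=\sum_q\sum_{\sigma,\sigma'}\sum_\Theta n(q,\Theta,\sigma)\,n(q,\Theta,\sigma'),
 \qquad\sum_\Theta n(q,\Theta,\sigma)^2\le2mw_\sigma^2.
\]
The inner sum in the formula for $E(\I)$ is thus at most $2mw_\sigma w_{\sigma'}$. It vanishes unless $\|q(t_\sigma-t_{\sigma'})\|\le2/U$. Majorizing this condition by $\Phi_U$ gives
\[
 E(\I)\lesssim\frac mU\sum_{D\le q<2D}\ \sum_{|j|\le U}\Big|\sum_\sigma w_\sigma e(qjt_\sigma)\Big|^2.
\]
Since $\sum w_\sigma\le\#X\le U$, the terms with $j=0$ contribute $O(mD\,\#X)$. A nonzero integer $h$ has $\lessapprox1$ representations as $qj$. So by \eqref{eq:sieve}, the other terms contribute
\[
 \lessapprox\frac mU\sum_{|h|\le2DU}\Big|\sum_\sigma w_\sigma e(ht_\sigma)\Big|^2\lesssim mD\,\#X.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:point}]
Two distinct points of $\T$ that are fractions with denominators below $2D$ are at distance at least $1/(4D^2)$. This exceeds $3/(DU)$.

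If $(x,t)$ is linked to $z'=(x',t')$ by $q$, then $t-t'$ is within $1/(DU)$ of a reduced fraction with denominator $q$. For two times in one slot, the two fractions are within $3/(DU)$ of each other, and so they coincide. Thus $F$ determines $q$.

Next fix $q$, and let $t,t^*$ be the times of two points of $\mathcal C$ linked to $z'$ by $q$. Then $t-t^*$ is within $2/(DU)$ of a multiple of $1/q$, and within $1/(DU)$ of a multiple of $1/q_0$. These two fractions coincide. So $t-t^*$ is within $1/(DU)$ of a multiple of $1/\gcd(q,q_0)$. Hence each $q$ occurs with $O(G)$ fibres.

It remains to show that $O(G\Xi)$ values of $q$ occur. Fix the time $t_0$ of one point of $\mathcal C$, choose real representatives of all times, and put $\xi=q_0(t_0-t')$. If $(x,t)\in\mathcal C$ is linked to $z'$ by $q$, there are integers $a_0,a$ with
\[
 |q_0(t_0-t)-a_0|\le1/U,\qquad|q(t-t')-a|\le1/U,\qquad\gcd(a,q)=1.
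\]
Put $b=qa_0+q_0a$. Then $(q,b)$ lies in the parallelogram
\[
 \Pi=\{(u,v)\in\R^2:|u|\le2D,\ |u\xi-v|\le4D/U\},
\]
whose area is $32D^2/U\le32Q/L^2$. Also $\gcd(q,b)=\gcd(q,q_0)\le G$. So $(q,b)$ is one of the first $G$ multiples of a primitive vector in $\Pi$ with positive first coordinate.

Order these primitive vectors by slope. Each consecutive pair forms, with the origin, a triangle in $\Pi$ of area at least $1/2$, and the triangles have disjoint interiors. Hence there are $O(\Xi)$ such vectors.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bohr}]
We may assume that $W$ is nonempty. Represent $Y$ in $[0,1)$, and let $b_q(y)$ be an integer nearest to $qy$.

\emph{Step 1: choice of a reference point.}
Let $q\in W$. If $b_q(y)/q=b_{q_0}(y)/q_0$, then $y$ is within $1/(DL)$ of a multiple of $1/\gcd(q,q_0)$. At most $3G\le\nu/2$ elements of $Y$ have this property. So at least $\nu/2$ elements satisfy
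\begin{equation}\label{eq:nondeg}
 \|qy\|\le2/L\qquad\text{and}\qquad q_0b_q(y)\ne qb_{q_0}(y).
\end{equation}

Sort these elements by the divisor $\gcd(q_0,b_{q_0}(y))$ of $q_0$, and then sort the $q\in W$ by their most frequent divisor. We find one $r\mid q_0$ and a set $W_1\subset W$ with $\#W_1\ge\#W/d(q_0)$, such that for each $q\in W_1$ the set
\[
 Y_q=\{y\in Y:\ \eqref{eq:nondeg}\text{ holds and }\gcd(q_0,b_{q_0}(y))=r\}
\]
has at least $\nu'=\nu/(2d(q_0))$ elements. By double counting, some $y_*$ lies in $Y_q$ for all $q$ in a set $W_2\subset W_1$ with
\begin{equation}\label{eq:W2}
 \#W_2\ge\nu'\#W_1/\#Y\gtrapprox\nu\,\#W/\#Y.
\end{equation}
Put $p=q_0/r$ and $c=b_{q_0}(y_*)/r$. Then $\gcd(p,c)=1$ and $|py_*-c|\le1/(rL)$. More generally, $\|py\|\le1/(rL)$ for every $y\in Y_q$.

\emph{Step 2: counting frequencies.}
We claim that each integer $h$ has $\lessapprox r$ representations
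\begin{equation}\label{eq:rep}
 h=jp+lq,\qquad|j|\le rL,\quad0<|l|\le L,\quad q\in W_2,
\end{equation}
with integers $j,l$. Given such a representation, put $h'=jc+lb_q(y_*)$. Then
\[
 |hy_*-h'|\le|j|\,|py_*-c|+|l|\,\|qy_*\|\le3,
\]
so $h$ determines $h'$ up to seven choices. Moreover,
\[
 ph'-ch=l\big(pb_q(y_*)-cq\big).
\]
This integer has size $O(N^3)$, and it is nonzero by \eqref{eq:nondeg}. By the divisor bound, there are $\lessapprox1$ choices for $l$ and for $pb_q(y_*)-cq$. The latter determines $q$ modulo $p$, because $\gcd(p,c)=1$. Since $p\ge D/r$, at most $r+1$ values of $q\in[D,2D)$ remain. Finally, $h$, $l$ and $q$ determine $j$. This proves the claim.

\emph{Step 3: orthogonality.}
Write $\widehat Y(h)=\sum_{y\in Y}e(hy)$. For $q\in W_2$, we expand $\Phi_L$ and separate its constant term to get
\[
 \nu'\le\sum_{y\in Y}\Phi_{rL}(py)\Phi_L(qy)
 \le\frac{C\,\#Y}L+\frac C{rL^2}\sum_{|j|\le rL}\ \sum_{0<|l|\le L}|\widehat Y(jp+lq)|.
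\]
The first term on the right is at most $16C\nu/G$, which is less than $\nu'/2$ for large $N$. We absorb it and sum over $q\in W_2$. There are $O(rL^2\#W_2)$ triples $(j,l,q)$, and the frequencies \eqref{eq:rep} satisfy $|h|\le4DL$. The Cauchy--Schwarz inequality, Step~2 and \eqref{eq:sieve} give
\[
 \nu'\#W_2\lessapprox\frac1{rL^2}\big(rL^2\#W_2\big)^{1/2}\Big(r\sum_{|h|\le4DL}|\widehat Y(h)|^2\Big)^{1/2}
 \lesssim\Big(\frac{D\,\#W_2\,\#Y}L\Big)^{1/2}.
\]
Thus $\nu^2\#W_2\lessapprox D\,\#Y/L$. Together with \eqref{eq:W2}, this proves the lemma.
\end{proof}

\section{Supplementary estimates}\label{sec:supp}

\subsection{Larger Lebesgue exponents}
The estimate of \cite{MV} gives the following statement for $p\ge6$.

\begin{corollary}
Let $5\le p\le\infty$. Then
\[
 \Big\|\sup_t|e^{it\Delta}f|\Big\|_{L^p(\T)}\lesssim_{s,p}\|f\|_{H^s(\T)}
\]
holds for $s>1/2-1/p$ and fails for $s<1/2-1/p$.
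\end{corollary}

\begin{proof}
Let $\|f\|_2=1$, with frequencies in $[-N,N]$. From \eqref{eq:L5N} and $\mathcal Mf\le2N^{1/2}$ we get $\|\mathcal Mf\|_p\lessapprox N^{1/2-1/p}$. Now sum over dyadic blocks as before. The Dirichlet kernel at $t=0$ gives the negative assertion.
\end{proof}

\subsection{Divergence sets}
Let $\mathcal D(f)$ be the set of $x$ at which either $S_k(t)f(x)$ diverges for some $t$, or $e^{it\Delta}f(x)$ does not tend to $\lim_kS_k(0)f(x)$ as $t\to0$. Put
\[
 \alpha(s)=\sup_{f\in H^s(\T)}\dim_H\mathcal D(f).
\]
Eceizabarrena--Luc\`a \cite[Theorem~1.1]{EL} proved that, for $0<\alpha\le1$ and $0\le s<(2-\alpha)/4$, some $f\in H^s(\T)$ satisfies $\limsup_{t\to0}|e^{it\Delta}f(x)|=\infty$ on a set of Hausdorff dimension $\alpha$. Hence
\begin{equation}\label{eq:EL}
 \alpha(s)\ge2-4s\qquad(1/4\le s<1/2).
\end{equation}
They conjectured equality, and proved that $\alpha(s)\le3-6s$ for $1/3<s\le1/2$. The analogous conjecture is false in every dimension $d\ge2$ \cite{FT}. On the circle we confirm it for $s\ge5/16$. With Demeter's level set bound in place of Theorem~\ref{thm:level}, the same argument would require $s\ge7/20$.

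\begin{corollary}[Dimension of divergence sets]
For $3/10<s<1/2$, we have $\alpha(s)\le\max\{2-4s,\ 7-20s\}$. In particular,
\[
 \alpha(s)=2-4s\qquad\text{for }5/16\le s<1/2.
\]
\end{corollary}

\begin{proof}
Let $f=\sum f_j\in H^s$ be decomposed as in Section~\ref{sec:main}. Fix $0<\sigma<s$ and put $\beta=\max\{2-4\sigma,7-20\sigma\}>0$. By \eqref{eq:cover}, the set
\[
 A_j=\{x:\mathcal Mf_j(x)>2^{j\sigma}\|f_j\|_2\}
\]
is covered by $O_\epsilon(2^{j(\beta+\epsilon)})$ arcs of length $2^{1-j}$. Therefore $\limsup_jA_j$ has Hausdorff dimension at most $\beta$.

Outside this set, $\mathcal Mf_j(x)\lesssim2^{-j(s-\sigma)}\|f\|_{H^s}$ for all large $j$. By \eqref{eq:cauchy}, the partial sums then converge uniformly in $t$, and so $x\notin\mathcal D(f)$. Letting $\sigma\to s$ proves the upper bound. For $s\ge5/16$ we have $7-20s\le2-4s$, and \eqref{eq:EL} gives equality.
\end{proof}

\end{document}
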